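\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Steklov eigenvalues and Coulomb energy]{Steklov eigenvalues and Coulomb energy on surfaces with many boundary components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be the supremum of the first normalized Laplace eigenvalue on a closed surface $M$. We prove that the supremum of the first normalized Steklov eigenvalue on $M$ with $b$ disks removed equals
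\[
\Lambda-\frac{\Lambda^2}{4\pi b}\Big(\log\frac b\Lambda+c_*\Big)+o\Big(\frac1b\Big).
\]
The constant $c_*$ is the same for every $M$. It is given by the ground state energy of the two-dimensional Coulomb gas, or equivalently by the linear term in the minimal logarithmic energy of points on the sphere.

We also determine the length, size and distribution of the boundary components of almost maximizers, and we obtain the corresponding sharp asymptotics for mixed Steklov-Neumann and Steklov-Dirichlet problems in genus zero.
\end{abstract}

\maketitle

\section{Introduction}

Isoperimetric inequalities for Steklov eigenvalues go back to Robert Weinstock \cite{W}, who solved the problem for the first eigenvalue of a simply connected domain in 1954. The case of several boundary components has been studied intensively since Ailana Fraser and Richard Schoen \cite{FS16} showed that maximizing metrics come from free boundary minimal surfaces in Euclidean balls.

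For a compact connected Riemannian surface $(\Om,g)$ with smooth boundary, the Steklov problem is
\[
\begin{cases}
\Delta_g f=0&\text{in }\Om,\\
\pa_n f=\sigma f&\text{on }\pa\Om,
\end{cases}
\]
where $n$ is the outward unit normal. We write its spectrum as $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$. Throughout, $M$ is a closed connected surface, orientable or not, and $M_b$ is the surface obtained by removing $b$ disks from $M$. Set
\[
\Sigma_k(M,b)=\sup_g\,\sigma_k(M_b,g)L_g(\pa M_b),\qquad
\Lambda=\Lambda_1(M)=\sup_g\,\lambda_1(M,g)\operatorname{Area}_g(M),
\]
where $\lambda_1$ is the first nonzero Laplace eigenvalue.

This paper has three aims:
\begin{itemize}
\item We compute $\Sigma_1(M,b)$ up to an error $o(1/b)$, for every $M$.
\item We describe the surfaces that are maximal up to such an error.
\item We find, to the same precision, the best constant in an inequality for the lowest eigenvalues of mixed Steklov problems.
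\end{itemize}

\subsection{Asymptotics of the optimal bound}
In genus zero the value of $\Sigma_1(S^2,b)$ is given by Weinstock's theorem for $b=1$ and by the critical catenoid for $b=2$ \cite{FS16}. Gerasim Kokarev \cite{Kok} proved that it never exceeds $8\pi$. Alexandre Girouard and Jean Lagac\'e \cite{GL} used homogenization to show that $\Sigma_1(M,b)\to\Lambda$ as $b\to\infty$; see also \cite{GKL}.

The closest earlier work is that of Mikhail Karpukhin and Daniel Stern \cite{KS1}. They proved that $\Lambda-\Sigma_1(M,b)\le Cb^{-1}\log b$ for every $M$. For the sphere, the projective plane, the torus and the Klein bottle they also proved the reverse inequality with a smaller constant, using quantitative stability of the known maximizers of $\lambda_1$. This leaves open whether the rate is correct for other surfaces, and whether the deficit divided by $b^{-1}\log b$ has a limit for any surface at all. We settle both questions and find the next term.

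To state the result, let $I_n$ be the minimum of $\sum_{i\ne j}\log|x_i-x_j|^{-1}$ over $n$ points of the unit sphere in $\R^3$. This is the energy in Smale's seventh problem \cite{Sm}. Laurent B\'etermin and Etienne Sandier \cite{BS} proved that there is a constant $C_{\log}$ with
\[
I_n=\big(\tfrac12-\log2\big)n^2-\tfrac12n\log n+C_{\log}\,n+o(n).
\]

\begin{thmA}
Let $c_*=1+\log(2\pi)+2C_{\log}$. For every closed surface $M$,
\[
\Sigma_1(M,b)=\Lambda-\frac{\Lambda^2}{4\pi b}\Big(\log\frac b\Lambda+c_*\Big)+o\Big(\frac1b\Big),\qquad b\to\infty .
\]
In particular,
\[
\Sigma_1(S^2,b)=8\pi-\frac{16\pi}{b}\Big(\log\frac b4+1+2C_{\log}\Big)+o\Big(\frac1b\Big).
\]
\end{thmA}

Thus the topology of $M$ enters the expansion only through the number $\Lambda$. Known bounds on $C_{\log}$ give $2.7241<c_*<2.7267$; see Subsection~\ref{sub:coulomb}. By \cite{KL}, the second formula also gives the supremum of $\sigma_1L$ over plane domains with $b$ boundary components. When $\Sigma_1(M,b)$ is attained, it is twice the area of the associated free boundary minimal surface.

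\subsection{The shape of almost maximizers}
Chiu-Yen Kao, Braxton Osting and \'Edouard Oudet \cite{KOO} computed maximizers of genus zero numerically and compared their boundary components with optimal point configurations on the sphere. Theorem A identifies the relevant energy as the logarithmic one. Its proof also gives information about individual boundary components.

Any metric on $M_b$ is conformal to the complement of $b$ geodesic disks in a closed surface of constant curvature. If $\sigma_1L\to\Lambda$, then along a subsequence the boundary measures converge to a multiple of the area measure of a metric $g_0$ that maximizes $\lambda_1$; see Proposition~\ref{known}. We scale $g_0$ so that $\lambda_1(g_0)=2$.

\begin{thmB}
Let $\Om_b$ be diffeomorphic to $M_b$, with $\sigma_1(\Om_b)=1$ and $L(\pa\Om_b)=\Sigma_1(M,b)-o(1/b)$. Pass to a subsequence as above. After $o(b)$ boundary components are discarded, the following hold uniformly for the remaining ones.
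\begin{enumerate}
\item[(i)] Each has length $(1+o(1))\Lambda/b$ in $\Om_b$.
\item[(ii)] Each bounds a disk of radius $(1+o(1))\Lambda/(4\pi b)$ with respect to $g_0$.
\end{enumerate}
Moreover, the centers of the disks become equidistributed with respect to the area of $g_0$.
\end{thmB}

\subsection{Bounds for mixed problems}
Let $\Om$ have genus zero, and write $\pa\Om=\pa_S\Om\sqcup\pa_*\Om$. We impose the Steklov condition on $\pa_S\Om$. Let $\sigma_1^N$ be the first nonzero eigenvalue with the Neumann condition on $\pa_*\Om$, and let $\sigma_0^D$ be the lowest eigenvalue with the Dirichlet condition there. The decomposition has \emph{type} $(b;b-1;m)$ if $b-1$ of the $b$ boundary components lie in $\pa_S\Om$ and the last one contains exactly $m$ arcs of $\pa_S\Om$. Arias-Marco, Dryden, Gordon, Hassannezhad, Ray and Stanhope \cite[Theorem 3.2]{AD} proved that then
\begin{equation}\label{ad}
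\min\{\sigma_1^N,\sigma_0^D\}L(\pa_S\Om)\le\tfrac12\Sigma_1\big(S^2,2(b-1)+m\big)<4\pi .
\end{equation}
They observed that $4\pi$ can be approached only with an unbounded number of boundary components. We determine the rate.

\begin{thmC}
Fix $m\ge0$. The supremum of $\min\{\sigma_1^N,\sigma_0^D\}L(\pa_S\Om)$ over surfaces of genus zero with boundary decomposition of type $(b;b-1;m)$ equals
\[
4\pi-\frac{4\pi}b\Big(\log\frac b2+1+2C_{\log}\Big)+o\Big(\frac1b\Big).
\]
\end{thmC}

To prove Theorem A, we compare the Steklov problem with the equation $\Delta\zeta=V\zeta$, with $\zeta=1$ on the holes, where $V$ is the energy density of a map from $M$ to a sphere. The fluxes of $\zeta$ through the holes behave like electric charges in a neutralizing background. Their Coulomb energy is one part of the deficit. The other part is proportional to the area of the holes, and balancing the two fixes the radius in Theorem B. For the upper bound we construct maps that are exactly balanced with respect to the given boundary measure and have energy at most $\Lambda$. This replaces quantitative stability, and it is the reason no knowledge of the maximizers of $\lambda_1$ is needed.

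Several ingredients come from earlier work. Uniformizing by geodesic disks and modifying eigenmaps near the holes are central to \cite{KS1}, and enlarging the target sphere to control an index is an idea of \cite{KS2}. Smearing of charges is due to Onsager. Our use of it, and the screening in Lemma~\ref{screen}, follow the approach of Sandier, Serfaty and Rougerie \cite{SS,RS}. Coulomb-type interactions also govern the minimal surface doublings of Chu and Stern \cite{CS}.

Section~\ref{sec:prelim} collects the background and a lemma on Coulomb energy. The lower and upper bounds in Theorem A are proved in Sections~\ref{sec:lower} and \ref{sec:upper}. Section~\ref{sec:app} contains the proofs of Theorems B and C, and a conjecture about higher eigenvalues.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background}

\begin{nota}
For a smooth metric $h$ and a bounded function $P$ on $M$, let
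\[
Q_P(w)=\int_M\big(|\nabla w|^2-Pw^2\big)\,dA_h .
\]
The \emph{index} of a quadratic form is the largest dimension of a subspace on which it is negative definite. We use the sign convention $\Delta=\dv\nabla$. The letters $c$ and $C$ denote positive constants that do not depend on $b$.
\end{nota}

Let $\Om\subset M$ be a smooth domain. Every smooth positive measure $\mu$ on $\pa\Om$ is the boundary measure of a metric conformal to $h$. For that metric, $\sigma_1\ge1$ if and only if the form $\int_\Om|\nabla w|^2-\int w^2d\mu$ has index one. In this case, with $L=\mu(\pa\Om)$, every vector-valued $\psi\in H^1(\Om)$ satisfies
\begin{equation}\label{poinc}
\int_\Om|\nabla\psi|^2\ge\int|\psi|^2d\mu-\frac1L\Big|\int\psi\,d\mu\Big|^2 .
\end{equation}
Removing a sufficiently small disk changes $\sigma_1L$ arbitrarily little. Hence $\Sigma_1(M,b)$ is nondecreasing in $b$ \cite[Proposition 4.3]{FS16}.

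We call $(h,V)$ a \emph{maximal pair} if the following conditions hold.
\begin{itemize}
\item $V$ is smooth, nonnegative, has finitely many zeros, and $\int V\,dA_h=\Lambda$.
\item $Q_V\ge0$ on $\{w:\int Vw\,dA_h=0\}$.
\item $V=|\nabla u|^2$ for a harmonic map $u$ from $M$ to a unit sphere.
\end{itemize}
The components of $u$ then lie in $\ker Q_V$, and $\frac12Vh$ is a maximizing metric with $\lambda_1=2$.

\begin{prop}\label{known}
\begin{enumerate}
\item[(i)] Every closed surface has a maximal pair.
\item[(ii)] Let $\Om_b$ be diffeomorphic to $M_b$, with $\sigma_1(\Om_b)=1$ and $L(\pa\Om_b)\to\Lambda$. After passing to a subsequence, there are constant curvature metrics $h_b\to h_0$, converging smoothly on $M$, and conformal identifications of $\Om_b$ with complements of $b$ disjoint geodesic disks in $(M,h_b)$. These can be chosen so that the boundary measures $\mu_b$ converge weakly to $V_0\,dA_{h_0}$, where $(h_0,V_0)$ is a maximal pair.
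\end{enumerate}
\end{prop}

These facts are known. Part (i), and the compactness of maximizing sequences of conformal classes, follow from \cite{P14,MS} and the strict monotonicity of $\Lambda_1$ in the topology \cite{P24,KPS}. The uniformization in (ii) is due to Haas and Maskit \cite{Ha,Ma}. The convergence of the measures is the qualitative stability theorem of \cite{KNPS}, which is applied in this way in \cite{KS1}.

We will meet potentials that change sign. They do not increase the supremum.

\begin{lemma}\label{signed}
If $P$ is smooth and $Q_P$ has index at most one, then $\int P\,dA_h\le\Lambda$.
\end{lemma}

\begin{proof}
For bounded $P\ge0$, the claim follows from the definition of $\Lambda$ by approximating $P$ in $L^2$ with smooth positive functions.

In general, let $\zeta$ minimize $Q_P$ under the constraint $0\le\zeta\le1$. By regularity for the obstacle problem, $\zeta\in W^{2,p}$ for all $p<\infty$. The function $P'=\zeta(\Delta\zeta+P\zeta)$ is nonnegative and equals $P\,1_{\{\zeta=1\}}$ almost everywhere. Integration by parts gives
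\[
Q_P(\zeta w)=\int\big(\zeta^2|\nabla w|^2-P'w^2\big)\le Q_{P'}(w).
\]
So $Q_{P'}$ has index at most one, and $\int P=-Q_P(1)\le-Q_P(\zeta)=\int P'\le\Lambda$.
\end{proof}

\subsection{Coulomb energy}\label{sub:coulomb}
On the torus $\T=\R^2/K\Z^2$, let $G$ be the function of mean zero with $-\Delta G=\delta_0-K^{-2}$. Put
\[
r_\T=\lim_{x\to0}\Big(G(x)+\frac1{2\pi}\log|x|\Big)=\frac1{2\pi}\log K+O(1).
\]
For a set $X$ of $n$ distinct points of $\T$, define
\[
W(X)=\sum_{x\ne x'\in X}G(x-x')+n\,r_\T,\qquad
\omega=\inf\Big\{\frac{W(X)}n:\ n\ge1,\ K=\sqrt n,\ |X|=n\Big\}.
\]
Periodic repetition does not change $W(X)/n$. Thus $\pi\omega$ is the ground state energy per particle of two-dimensional jellium. By \cite{SS,BS}, or \cite{La} in this normalization,
\[
2\pi\omega=C_{\log}-\tfrac12\log(4\pi),\qquad \log2-\tfrac34\le C_{\log}\le-0.0556 .
\]
The upper bound comes from the triangular lattice. The first relation says that
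\begin{equation}\label{cstar}
c_*=1+\log(8\pi^2)+4\pi\omega,
\end{equation}
and we prove Theorem A with $c_*$ in this form.

Let $\delta_x^\eta$ be the uniform probability measure on the circle of radius $\eta$ about $x$. The function $G(x)+\frac1{2\pi}\log|x|-\frac{|x|^2}{4K^2}$ is harmonic near $0$. Hence, for $\eta<K/4$,
\begin{equation}\label{self}
\iint G(y-y')\,d\delta_x^\eta(y)\,d\delta_x^\eta(y')=\frac1{2\pi}\log\frac1\eta+r_\T+\frac{\eta^2}{2K^2}.
\end{equation}

Write $\square_K=(-K/2,K/2)^2$. Let $e(K,\eta)$ be the infimum of $\int_{\square_K}|\E|^2$ over all vector fields $\E$ that satisfy
\[
\dv\E=\sum_{x\in X}\delta_x^\eta-1\quad\text{in }\square_K
\]
for some finite multiset $X\subset\R^2$. No boundary condition is imposed.

\begin{lemma}\label{screen}
For $0<\eta\le\frac12$ we have $\displaystyle\liminf_{K\to\infty}\frac{e(K,\eta)}{K^2}\ge\omega+\frac1{2\pi}\log\frac1\eta$.
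\end{lemma}

\begin{proof}
Let $(X,\E)$ be admissible, with $\int|\E|^2\le CK^2$. Put $s=K^{3/4}$. Choose a cutoff $\chi$ that equals $1$ on $\square_{K-2s}$, is supported in $\square_{K-s}$, and has $|\nabla\chi|\le C/s$. Regard $\chi\E$ as a field on $\T=\R^2/K\Z^2$.

The function $g=\nabla\chi\cdot\E$ satisfies $\|g\|_2\le CK^{1/4}$. Its mollification $g'$ at scale $K^{1/2}$ satisfies $\|g'\|_\infty\le CK^{-1/4}$, and $g'-g=\dv\E'$ with $\|\E'\|_2\le CK^{3/4}$. Choose $\alpha$ with $\|g'\|_\infty\le\alpha\le CK^{-1/4}$ so that $n=(1+\alpha)K^2$ is an integer. Let $X_0$ consist of the points of $X$ whose circles lie in $\square_{K-2s}$. Then
\[
\dv(\chi\E+\E')=\sum_{x\in X_0}\delta_x^\eta+f-(1+\alpha),\qquad
f=\chi\sum_{x\in X\setminus X_0}\delta_x^\eta+(1-\chi)+\alpha+g'\ge0 .
\]
The mass of $f$ is the positive integer $n_1=n-|X_0|$. Test the equation for $\E$ with a cutoff that equals $1$ on $\square_{K-4s}$ and is supported in $\square_{K-3s}$. This gives $|X_0|\ge K^2-CK^{7/4}$, so $n_1\le CK^{7/4}$.

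Now choose $n$ independent random points: one with law $\delta_x^\eta$ for each $x\in X_0$, and $n_1$ with law $f/n_1$. Call the laws $\rho_i$ and their sum $\rho$. The expectation of $\sum_{i\ne j}G(y_i-y_j)$ is
\[
\iint G\,d\rho\,d\rho-\sum_i\iint G\,d\rho_i\,d\rho_i .
\]
The first term is at most $\int|\chi\E+\E'|^2\le\int|\E|^2+o(K^2)$. Every integral in the sum is nonnegative, and \eqref{self} evaluates those belonging to $X_0$. So some configuration $Y$ has
\[
W(Y)\le\int|\E|^2-\frac{|X_0|}{2\pi}\log\frac1\eta+n_1r_\T+o(K^2)
=\int|\E|^2-\frac{K^2}{2\pi}\log\frac1\eta+o(K^2).
\]
Rescaling $\T$ to have area $n$ adds $\frac n{4\pi}\log(1+\alpha)=o(K^2)$ to $W(Y)$, and the result is at least $n\omega$.
\end{proof}

\subsection{Cells}
Both halves of the proof of Theorem A use the following decomposition.

\begin{lemma}\label{cells}
Fix $K>0$. Let $h$ range over a compact family of smooth metrics, let $V\ge0$ satisfy $\|V\|_{C^1}\le C$, and let $c/b\le q\le C/b$. Then $M$ contains disjoint open sets, called blocks, with the following properties.
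\begin{enumerate}
\item[(i)] Each block has an isothermal coordinate $y$ in which it is a square tiled by translates of $\square_K$, called cells.
\item[(ii)] On a block, $V\,dA_h=q\,(1+O(b^{-1/8}))\,dy$. A unit length in $y$ has $h$-length between $cb^{-1/2}$ and $Cb^{-7/16}$.
\item[(iii)] The integral of $V$ outside the blocks is $O(b^{-1/8})$, and $O(b^{3/4})$ cells touch the boundary of a block.
\item[(iv)] If $V$ is fixed and positive almost everywhere, the area outside the blocks tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Triangulate $M$ so that each triangle lies in an isothermal chart with uniform bounds. In each chart take a square grid of mesh $b^{-1/4}$. Keep the squares that lie in the triangle and at whose center the density $a$ of $V\,dA_h$ is at least $b^{-1/8}$. On such a square the density is $a(1+O(b^{-1/8}))$. Multiply the coordinate by $(a/q)^{1/2}$, and take as a block the largest concentric square whose side is a multiple of $K$. There are $O(b^{1/2})$ blocks, each with $O(b^{1/4})$ cells along its boundary, and all assertions follow.
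\end{proof}

\section{Surfaces with large first eigenvalue}\label{sec:lower}

\begin{prop}\label{lower}
$\displaystyle\Sigma_1(M,b)\ge\Lambda-\frac{\Lambda^2}{4\pi b}\Big(\log\frac b\Lambda+c_*\Big)-o\Big(\frac1b\Big)$.
\end{prop}

Fix a maximal pair $(h,V)$, and let $F=\ker Q_V$. Fix $\delta>0$ and a configuration $X$ of $n$ points on the torus of side $K=\sqrt n$ with $W(X)\le n(\omega+\delta)$. After a translation we regard $X$ as a subset of $\square_K$. Constants in this section may depend on these choices. Put
\[
q=\frac\Lambda b\big(1+b^{-1/20}\big),\qquad \eps^2=\frac q{8\pi^2},\qquad \kappa=b^{-3/5},\qquad \beta=b^{-0.93}.
\]

\subsection{The construction}
In every cell of Lemma~\ref{cells}, remove the disks of $y$-radius $\eps$ centered at the points of $X$. The number of these holes is $(\Lambda/q)(1+O(b^{-1/8}))$. Their $h$-radii are $O(b^{-15/16})$, and their centers are at least $cb^{-1/2}$ apart.

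Next remove $O(b^{0.94})$ auxiliary coordinate disks of radius $1/b$, in such a way that every point of $M$ is within $b^{-0.47}$ of one of them. We can arrange that all centers are still $cb^{-1/2}$ apart. For large $b$, at most $b$ disks $D_j$ have been removed. Let $D=\bigcup D_j$ and $\Om=M\setminus D$.

Let $B_j$ be the disk concentric with $D_j$ whose radius is $\kappa^{-1/2}$ times larger, and let $B=\bigcup B_j$. The $B_j$ are disjoint and have $h$-radii $O(b^{-0.6375})$. The holes of the first kind fill the fraction $\pi\eps^2=q/8\pi$ of each cell, and the auxiliary holes have total area $O(b^{-1.06})$. So for every fixed continuous function $\varphi$,
\begin{equation}\label{riem}
\int_D\varphi=\frac q{8\pi}\int_M\varphi+o\Big(\frac1b\Big),\qquad
\kappa\int_B\varphi=\frac q{8\pi}\int_M\varphi+o\Big(\frac1b\Big).
\end{equation}
In particular, $B$ has area $O(b^{-2/5})$.

\begin{lemma}\label{sup}
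If $|\Delta g|\le1$ in $\Om$ and $g=0$ on $\pa\Om$, then $|g|\le Cb^{-0.94}\log b$.
\end{lemma}

\begin{proof}
We may assume that $A=\max|g|=g(x_0)$. Take an isothermal coordinate $z$ centered at an auxiliary hole near $x_0$, with $|z(x_0)|\le R/2$ and $R=Cb^{-0.47}$. The maximum principle on $\Om\cap\{|z|<R\}$ gives
\[
g\le A\,\frac{\log(b|z|)}{\log(bR)}+C(R^2-|z|^2).
\]
At $x_0$ this implies $A\le A(1-c/\log b)+CR^2$.
\end{proof}

Let $v_0$ solve $-\Delta v_0=V(1-v_0)$ in $\Om$ and vanish on $D$. Then $0\le v_0\le1$, and so $v_0\le\beta$ by Lemma~\ref{sup}. Let $\mathcal M$ be the finite-dimensional span of $1$ and the squares of elements of $F$. There is a unique $\varphi_0\in\mathcal M$ with
\begin{equation}\label{moment}
\int_M V\varphi_0\,\varphi=-\int_M v_0\,\Delta\varphi\qquad\text{for all }\varphi\in\mathcal M .
\end{equation}
It satisfies $\int V\varphi_0=0$ and $\|\varphi_0\|_{C^1}\le C\beta$. Set
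\[
V'=V\Big(1-\frac q{8\pi}-\delta q+\varphi_0\Big).
\]
Let $v$ solve $-\Delta v=V'(1-v)$ in $\Om$ and vanish on $D$, and put $\zeta=1-v$. Lemma~\ref{sup} gives $0\le v\le\beta$. Since $\Delta(v-v_0)=O(\beta)$, it also gives $|v-v_0|\le C\beta^2$.

We equip $\pa\Om$ with the measure $\mu=\pa_n\zeta\,ds$, which is positive by Hopf's lemma.

\begin{lemma}\label{length}
$\displaystyle\mu(\pa\Om)\ge\Lambda-\frac{\Lambda q}{4\pi}\Big(\log\frac{8\pi^2}q+1+4\pi\omega+8\pi\delta\Big)-o\Big(\frac1b\Big)$.
\end{lemma}

\begin{proof}
By the divergence theorem and \eqref{riem},
\[
\mu(\pa\Om)=\int_\Om V'(1-v)=\Lambda-\frac{\Lambda q}{4\pi}-\delta\Lambda q-\int V'v+o(1/b).
\]
The equation for $v$ gives $\int|\nabla v|^2\le\int V'v$, and hence $\int V'v\le2\int V'v-\int|\nabla v|^2$.

Let $\phi$ be a periodic solution of $\Delta\phi=\sum_{x\in X}\delta_x^\eps-1$. By \eqref{self},
\[
\int_{\square_K}|\nabla\phi|^2=W(X)+\frac n{2\pi}\log\frac1\eps+O(\eps^2).
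\]
Also, $\nabla\phi$ is bounded on $\pa\square_K$ independently of $\eps$. Since $v$ vanishes on the holes, each block $\mathcal B$ satisfies $\int_{\mathcal B}v\,dy=\int_{\mathcal B}\nabla v\cdot\nabla\phi-\int_{\pa\mathcal B}v\,\pa_n\phi$. Thus
\[
2q\int_{\mathcal B}v\,dy-\int_{\mathcal B}|\nabla v|^2\le q^2\int_{\mathcal B}|\nabla\phi|^2+Cq\beta\,|\pa\mathcal B|,
\]
with the perimeter measured in $y$.

Sum over the blocks. By Lemma~\ref{cells}, the boundary terms add up to $O(\beta b^{-1/4})$. Replacing $q\,dy$ by $V'dA_h$, and including the complement of the blocks, costs $O(\beta b^{-1/8})$. Both errors are $o(1/b)$. Therefore
\[
\int V'v\le\Lambda q\Big(\omega+\delta+\frac1{4\pi}\log\frac{8\pi^2}q\Big)+o(1/b).\qedhere
\]
\end{proof}

\subsection{The first eigenvalue}

\begin{lemma}\label{index}
For large $b$, the first Steklov eigenvalue of $(\Om,\mu)$ is at least $1$.
\end{lemma}

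\begin{proof}
Since $\Delta\zeta=V'\zeta$, integration by parts gives
\[
\int_\Om|\nabla(\zeta w)|^2-\int(\zeta w)^2d\mu=\int_\Om\zeta^2\big(|\nabla w|^2-V'w^2\big)=:Q'(w).
\]
We must show that $Q'$ has index at most one.

\smallskip
\noindent\underline{Step 1: filling the holes.}
Given $w\in H^1(\Om)$, let $\tilde w$ agree with $w$ outside $B$ and be harmonic in each $B_j$. Fix $j$, let $R$ be the $h$-radius of $B_j$, and put $A=B_j\setminus D_j$. On $A$ write $w=w_N+w_0$, where $w_N$ is harmonic, equals $w$ on $\pa B_j$, and satisfies the Neumann condition on $\pa D_j$. Let
\[
e=\int_{B_j}|\nabla\tilde w|^2,\qquad e_0=\int_A|\nabla w_0|^2 .
\]
In the $l$th Fourier mode, the ratio of the energies of $w_N$ and $\tilde w$ is $(1-\kappa^l)/(1+\kappa^l)$. The same expansion gives $\int_A|\nabla(w_N-\tilde w)|^2\le C\kappa e$. Using the Poincar\'e inequality for functions that vanish on $\pa B_j$, we obtain
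\[
\int_A|\nabla w|^2\ge(1-2\kappa)e+e_0,\qquad \int_A(w-\tilde w)^2\le CR^2(e_0+\kappa e).
\]
It follows that
\[
\int_AV'w^2\le(1+\beta)\int_AV'\tilde w^2+C\beta^{-1}R^2(e_0+\kappa e).
\]
Here $\beta^{-1}R^2=O(b^{-0.345})$, so the coefficient of $e_0$ is small and the coefficient of $e$ is $O(\beta)$.

As $\tilde w$ is harmonic, the coordinate mean of $\tilde w^2$ over $D_j$ is at least its mean over $B_j$ minus $Ce$. Hence
\[
\int_AV'\tilde w^2\le(1-\kappa)\int_{B_j}V'\tilde w^2+C\kappa R\,\|\tilde w\|^2_{H^1(B_j)} .
\]
Finally, $1-2\beta\le\zeta^2\le1$. Altogether we have $Q'(w)\ge\tilde Q(\tilde w)$, where $\tilde Q$ is the following form on $H^1(M)$:
\[
\tilde Q(w)=\int_{M\setminus B}\zeta^2\big(|\nabla w|^2-V'w^2\big)+\int_B\big((1-2\kappa)|\nabla w|^2-(1-\kappa)V'w^2\big)-C\beta\|w\|_{H^1(B)}^2 .
\]
The map $w\mapsto\tilde w$ is linear. So it suffices to show that $\tilde Q\ge0$ on $\{w:\int Vw=0\}$.

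\smallskip
\noindent\underline{Step 2: perturbation.}
The form $\mathcal P=\tilde Q-Q_V$ has norm $O(\kappa)$ on $H^1(M)$. If $\int Vw=0$, write $w=f+g$, where $f\in F$ and $g$ is orthogonal to $F$ and to the constants in $L^2(V\,dA_h)$. Then $Q_V(w)=Q_V(g)\ge c\|g\|_{H^1}^2$, and so
\[
\tilde Q(w)\ge\mathcal P(f)-C\kappa^2\|f\|^2 .
\]
Note that $\kappa^2=o(1/b)$.

Normalize $f$ by $\int Vf^2=1$. We have $|\nabla f|^2-Vf^2=\frac12\Delta(f^2)$. Up to an error $O(\beta^2+\beta\operatorname{Area}(B))=o(1/b)$,
\[
\mathcal P(f)=-\int v_0\,\Delta(f^2)+\int(V-V')f^2-\kappa\int_B\big(2|\nabla f|^2-Vf^2\big).
\]
By \eqref{moment}, the first two terms add up to $\frac q{8\pi}+\delta q$. By \eqref{riem} and $\int|\nabla f|^2=1$, the last term is $-\frac q{8\pi}+o(1/b)$. Thus $\mathcal P(f)=\delta q+o(1/b)$ uniformly in $f$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
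Combine Lemmas~\ref{length} and \ref{index} with the monotonicity of $\Sigma_1(M,b)$ in $b$ and with \eqref{cstar}. Then let $\delta\to0$.
\end{proof}

\section{The upper bound}\label{sec:upper}

In this section $\Om=\Om_b$ is diffeomorphic to $M_b$ and has $\sigma_1=1$. We assume that its boundary length $L$ satisfies
\begin{equation}\label{almost}
\Lambda-L\le\frac{\Lambda^2}{4\pi b}(\log b+C).
\end{equation}
Since $L\le\Lambda$ \cite{GKL}, Proposition~\ref{known}(ii) applies, and we pass to a subsequence as there. So $\Om$ is the complement of geodesic disks $D_j$ in $(M,h_b)$, with centers $p_j$ and radii $r_j$. The boundary measure is $\mu=\mu_b$, and the limit is $(h_0,V_0)$.

\begin{prop}\label{upper}
Along this subsequence, $\displaystyle\Lambda-L\ge\frac{\Lambda^2}{4\pi b}\Big(\log\frac b\Lambda+c_*\Big)-o\Big(\frac1b\Big)$.
\end{prop}

By Proposition~\ref{lower}, every sequence with $L=\Sigma_1(M,b)-o(1/b)$ satisfies \eqref{almost}. Hence Propositions~\ref{lower} and \ref{upper} together prove Theorem A.

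\subsection{Balanced maps}
Let $F=\ker Q_{V_0}$, with the norm of $L^2(V_0\,dA_{h_0})$, and let $d=\dim F$.

\begin{lemma}\label{test}
For large $b$ there is a smooth map $u=u_b:M\to S^d\subset\R^{d+1}$ such that
\[
\int u\,d\mu_b=0,\qquad\int_M|\nabla u|^2dA_{h_b}\le\Lambda,\qquad\|u\|_{C^3}\le C,
\]
and $|\nabla u_b|^2\to V_0$ uniformly.
\end{lemma}

\begin{proof}
For small $t\in F$, put $\nu_t=(1+t)V_0$ and $H_t=\{w\in H^1(M):\int w\nu_t\,dA_{h_b}=0\}$. Consider the problem of minimizing $\int|\nabla u|^2dA_{h_b}$ among maps $u:M\to S^d$ with all components in $H_t$.

\smallskip
\noindent\underline{Step 1: regularity.}
Let $u_0$ be the harmonic map of the maximal pair. Its components lie in $F$, so we may regard it as a map to $S^d$. The matrix $\int(I-u_0\otimes u_0)V_0$ is invertible. Therefore, for small $t$ and large $b$, a small conformal transformation of $S^d$ makes $u_0$ admissible. Minimizers thus exist, and their energy is at most $\Lambda+o(1)$ as $b\to\infty$ and $t\to0$.

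A weak limit $u'$ of such minimizers has $\int u'V_0=0$ and $|u'|=1$, so its energy is at least $\Lambda$. Hence the convergence is strong in $H^1$, the components of $u'$ lie in $F$, and $|\nabla u'|^2=V_0$.

In particular the constraint is nondegenerate at every minimizer, and the Euler-Lagrange equation reads
\begin{equation}\label{EL}
-\Delta u=Pu+\nu_t\,\xi,\qquad P=|\nabla u|^2-(\xi\cdot u)\nu_t,\qquad\xi\in\R^{d+1}.
\end{equation}
Testing with the fields $a-(a\cdot u)u$, $a\in\R^{d+1}$, shows that $\xi\to0$. So $u$ has bounded tension field, and its energy does not concentrate. Regularity theory for such maps \cite{He,DT} upgrades the convergence to $C^\infty$. Consequently, for small $t$ and large $b$, all minimizers are bounded in $C^4$, and both $P$ and $|\nabla u|^2$ are as close to $V_0$ in $C^1$ as we wish.

\smallskip
\noindent\underline{Step 2: the energy bound.}
The restriction of $Q_{V_0}$ to $\{\int V_0w=0\}$ is nonnegative with kernel $F$. So $Q_P|_{H_t}$ has exactly $d$ eigenvalues near zero, and the others are bounded below by a positive constant. Let $F_t\subset H_t$ be the sum of the eigenspaces for these $d$ eigenvalues.

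By \eqref{EL}, the $d+1$ components of $u$ lie in $F_t$. Hence $a\cdot u\equiv0$ for some unit vector $a$, and then $a\cdot\xi=0$. For smooth $w\in H_t$, the variation $(u+swa)/\sqrt{1+s^2w^2}$ preserves the constraint to first order. Along it, the Lagrangian $\int|\nabla u|^2-2\xi\cdot\int u\nu_t$ changes by $s^2Q_P(w)+o(s^2)$. Minimality gives $Q_P\ge0$ on $H_t$. By Lemma~\ref{signed},
\[
\int|\nabla u|^2=\int P\le\Lambda .
\]

\smallskip
\noindent\underline{Step 3: continuity in $t$.}
Let $u'$ be another minimizer for the same $b$ and $t$, with potential $P'$. Then $Q_P(u')=\int|\nabla u'|^2-\int P=0$. So $u'$ solves $-\Delta u'=Pu'+\nu_t\xi''$ for some $\xi''$. Subtracting its own equation \eqref{EL} shows that $(P-P')u'$ is $\nu_t$ times a constant vector. On an open set where $\nu_t>0$ and $du'\ne0$, this forces the vector to vanish. Hence $P=P'$.

Thus, for fixed $b$, the potential $P$ depends only on $t$. If $t_i\to t$, a limit of minimizers satisfies \eqref{EL} with a potential $P$ for which $Q_P\ge0$ on $H_t$, and is therefore a minimizer. It follows that $P$ and $F_t$ depend continuously on $t$.

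\smallskip
\noindent\underline{Step 4: balancing.}
Let $\Pi_t:F\to F_t$ be the $L^2$ projection. It is an isomorphism, and it is close to the inclusion in $C^1$. Define $\Theta(t)\in F$ by $\langle\Theta(t),f\rangle=\int\Pi_tf\,d\mu_b$ for all $f\in F$. Since $\Pi_tt\in H_t$,
\[
\langle\Theta(t),t\rangle=\int\Pi_tt\,\big(d\mu_b-V_0\,dA_{h_b}\big)-\int(\Pi_tt)\,t\,V_0\,dA_{h_b}.
\]
The first integral tends to zero uniformly in $t$ as $b\to\infty$, and the second is at least $\frac12\|t\|^2$. On any fixed small sphere in $F$ we thus have $\langle\Theta(t),t\rangle<0$ for large $b$. By Brouwer's theorem, $\Theta$ has a zero $t_b$, and we may take $t_b\to0$. Every function in $F_{t_b}$ has $\mu_b$-mean zero, so any minimizer for $t_b$ has the required properties.
\end{proof}

\subsection{The charges}
From now on the metric is $h_b$, the map $u$ is that of Lemma~\ref{test}, and
\[
V=|\nabla u|^2,\qquad q=\frac\Lambda b,\qquad\ell=\log b,\qquad r_*=\frac{\ell^5}b .
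\]
Let $v$ solve $-\Delta v=V(1-v)$ in $\Om$ and vanish on $D=\bigcup D_j$. Put $\zeta=1-v$, so that $0\le\zeta\le1$. Let $\nu=\pa_n\zeta\,ds\ge0$. Denote by $\nu_j$ its restriction to $\pa D_j$, and write the mass of $\nu_j$ as $\theta_jq$. On $M$ we have
\begin{equation}\label{pde}
\Delta v=\nu-\tilde V,\qquad\tilde V=V\zeta\,1_\Om,\qquad\text{and}\qquad\int Vv=\int\big(|\nabla v|^2+Vv^2\big).
\end{equation}
Applying \eqref{poinc} to $\zeta u$ gives
\[
L\le\int_\Om\big(|\nabla\zeta|^2+V\zeta^2\big)=\nu(\pa\Om)=\int\tilde V\le\Lambda .
\]
It follows that
\begin{equation}\label{apriori}
\int_DV+\int|\nabla v|^2\le\int(V-\tilde V)\le\Lambda-L\le\frac{bq^2}{4\pi}(\ell+C).
\end{equation}

Let $J$ be the set of $j$ with $r_j\le r_*$ and $V(p_j)\ge\ell^{-2}$. Call a hole \emph{large} if $r_j>r_*$ and $\pa D_j$ meets $\{V\ge\frac12\ell^{-2}\}$.

\begin{lemma}\label{small}
The large holes satisfy $\sum r_j^2\le C\ell^3/b$. Moreover, $\sum_{j\notin J}\theta_j\le Cb\,\ell^{-2}$.
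\end{lemma}

\begin{proof}
Since $V$ is uniformly Lipschitz, a large hole has $\int_{D_j}V\ge c\,\ell^{-2}\min(r_j,\ell^{-2})^2$. With \eqref{apriori} this gives the first claim, and shows that there are at most $Cb\,\ell^{-7}$ large holes.

For Lipschitz $\chi\ge0$, \eqref{pde} and \eqref{apriori} give
\[
\int\chi\,d\nu\le\int\chi V+C\|\nabla\chi\|_2\sqrt{\ell/b}.
\]
First take for $\chi$ the maximum, over the large holes, of cutoffs that equal $1$ on $D_j$ and vanish outside the disk of twice the radius. Then $\|\nabla\chi\|_2^2\le Cb\,\ell^{-7}$, so the large holes have total charge $O(\ell^{-3})$.

Every other hole with $j\notin J$ has its boundary in $\{V\le2\ell^{-2}\}$. Take for $\chi$ a function of $\ell^2V$ that equals $1$ on this set and vanishes where $V\ge3\ell^{-2}$. This bounds the total charge of those holes by $C\ell^{-2}$.
\end{proof}

Put $S=\sum_{j\in J}(\theta_j-1)^2+(b-|J|)$. Lemma~\ref{small} and $\nu(\pa\Om)\ge L$ give
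\begin{equation}\label{squares}
\sum_{j\in J}\theta_j^2=S+2\sum_{j\in J}\theta_j-b\ge b+S-Cb\,\ell^{-2}.
\end{equation}

For $j\in J$ we use an isothermal coordinate $z$ centered at $p_j$ in which $h_b=(1+O(|z|^2))|dz|^2$ and geodesic disks about $p_j$ are round. We measure $r_j$ in this coordinate, which changes it by a factor $1+o(1)$.

Fix $\eta\in(0,\frac12]$; constants may now depend on $\eta$. Let $B_j=\{|z|<R_j\}$, where
\[
R_j=\eta\sqrt{q/V(p_j)} .
\]
Let $f_j\ge0$ be the Green potential of $\nu_j$ in $B_j$, extended by zero. Then $-\Delta f_j=\nu_j-\nu_j'$, where $\nu_j'$ is a positive measure on $\pa B_j$ with the same mass as $\nu_j$. Set $v'=v+\sum_{j\in J}f_j$. Finally, let $N$ be the sum of $\theta_i\theta_j$ over pairs of distinct $i,j\in J$ with $\operatorname{dist}(p_i,p_j)\le b^{-3/4}$.

\begin{lemma}\label{onsager}
We have
\begin{equation}\label{ons}
\int|\nabla v|^2\ge\int|\nabla v'|^2+\frac{q^2}{4\pi}\sum_{j\in J}\theta_j^2\log\frac{R_j^2}{r_j^2}+cq^2\ell N-\eta^2bq^2 .
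\end{equation}
Consequently,
\begin{equation}\label{boot}
S+N\le Cb\,\frac{\log\ell}\ell,\qquad\int|\nabla v|^2\ge\frac{bq^2}{4\pi}(\ell-C\log\ell).
\end{equation}
\end{lemma}

\begin{proof}
Let $f=\sum f_j$, and let $\nu'\ge0$ be obtained from $\nu$ by replacing $\nu_j$ with $\nu_j'$ for $j\in J$. Then $\Delta v'=\nu'-\tilde V$, and
\[
\int|\nabla v|^2-\int|\nabla v'|^2=\int f\,d(\nu+\nu')-2\int f\tilde V\ge\sum_{i,j\in J}\int f_j\,d\nu_i-2\int fV .
\]
The capacity of $D_j$ in $B_j$ is $2\pi/\log(R_j/r_j)$, so
\[
\int f_j\,d\nu_j\ge\frac{\theta_j^2q^2}{2\pi}\log\frac{R_j}{r_j}.
\]
If $\operatorname{dist}(p_i,p_j)\le b^{-3/4}$, the Green function of $B_j$ is at least $c\ell$ on $\pa D_i\times\pa D_j$, because $R_j\ge cb^{-1/2}$. The other terms with $i\ne j$ are nonnegative. The torsion function of $B_j$ is at most $R_j^2/4$, which gives $\int f_jV\le\frac12\eta^2\theta_jq^2$. Since $\sum\theta_j\le b$, this proves \eqref{ons}.

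For $j\in J$ we have $\log(R_j^2/r_j^2)\ge\ell-C\log\ell$. Insert this and \eqref{squares} in \eqref{ons}, and compare with \eqref{apriori}. This gives \eqref{boot}.
\end{proof}

\begin{lemma}\label{local}
$\displaystyle\int|\nabla v'|^2\ge bq^2\Big(\omega+\frac1{2\pi}\log\frac1\eta-o(1)\Big)$.
\end{lemma}

\begin{proof}
Fix $K>4$. Lemma~\ref{cells} provides $(1+o(1))b/K^2$ cells. Attach three numbers to each cell:
\begin{itemize}
\item the integral of $(V-\tilde V)/q$ over the cell;
\item the mass of $q^{-1}\sum_{j\notin J}\nu_j$ in the cell;
\item the sum of $(\theta_j-1)^2$ over those $j\in J$ for which $\pa B_j$ meets the cell.
\end{itemize}
Each circle $\pa B_j$ meets a bounded number of cells. By \eqref{apriori}, Lemma~\ref{small} and \eqref{boot}, each of the three numbers has sum $o(b)$ over all cells. After discarding $o(b)$ cells, we may assume that all three tend to zero uniformly.

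Take any sequence of remaining cells, with $b\to\infty$, on which $\E=q^{-1}\nabla v'$ is bounded in $L^2$. In the coordinate $y$,
\[
\dv\E=q^{-1}\sum_{j\in J}\nu_j'-1+o(1)\quad\text{in }\square_K,
\]
where the error is measured in total variation. The circles that occur have radius $\eta+o(1)$ and mass $1+o(1)$. They are asymptotically uniformly charged, because $r_j/R_j\to0$. Testing with a cutoff bounds the number of circles that meet $\square_{K-4}$. So along a subsequence, $\E$ converges weakly to a field that is admissible for $e(K-4,\eta)$.

By lower semicontinuity, every remaining cell carries energy at least $q^2(e(K-4,\eta)-o(1))$. Sum over the cells, let $K\to\infty$, and apply Lemma~\ref{screen}.
\end{proof}

\subsection{The area of the holes}
Let $J_0$ consist of those $j\in J$ such that $\frac12\le\theta_j\le2$ and no other $i\in J$ with $\theta_i\ge\frac12$ has $\operatorname{dist}(p_i,p_j)\le b^{-3/4}$. By \eqref{boot},
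\begin{equation}\label{J0}
(b-|J_0|)+\sum_{j\in J\setminus J_0}\theta_j^2\le Cb\,\frac{\log\ell}\ell .
\end{equation}
The disks $U_j=\{|z|<\rho\}$, with $\rho=\frac13b^{-3/4}$ and $j\in J_0$, are disjoint. Put $s_j=\pi r_j^2V(p_j)$.

\begin{lemma}\label{dipole}
$\displaystyle\Lambda-L\ge\int|\nabla v|^2+2\sum_{j\in J_0}s_j-o(1/b)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a radial cutoff that equals $1$ on the disk of radius $\frac12$ and is supported in the unit disk. For $j\in J_0$ define, on $U_j\setminus D_j$,
\[
\tau_j(z)=\chi(z/\rho)\,\frac{r_j^2}{|z|^2}\,du_{p_j}(z).
\]
Set $\tau=\sum\tau_j$ and $\psi=\zeta u+\tau$. The values of $\tau_j$ are orthogonal to $u(p_j)$, so $|\tau|\le Cr_*$ and $|u\cdot\tau|\le Cr_*^2$. By \eqref{poinc},
\[
L-Cr_*^2\le\int_\Om|\nabla\psi|^2\le\int_{\Om'}|\nabla\psi|^2,\qquad\Om'=M\setminus\bigcup_{j\in J_0}D_j .
\]
We expand the last integral.

First, \eqref{pde} gives
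\[
\int_{\Om'}|\nabla(\zeta u)|^2=\int_{\Om'}V-\int Vv\le\Lambda-\sum_{j\in J_0}s_j-\int|\nabla v|^2+O(br_*^3).
\]

Second, $\nabla u=du_{p_j}+O(|z|)$ on $U_j$, and direct integration gives
\[
\int_{\Om'}|\nabla\tau_j|^2=s_j+O(r_*^4\rho^{-2}),\qquad
\int_{\Om'}\nabla u\cdot\nabla\tau_j=-s_j+O(r_*^2\rho).
\]
So the terms $|\nabla\tau|^2+2\nabla u\cdot\nabla\tau$ contribute $-\sum s_j+o(1/b)$.

It remains to bound $\int\nabla(vu)\cdot\nabla\tau$. We have $|u\cdot\nabla\tau_j|\le C\rho|\nabla\tau_j|$ and $\|\nabla\tau_j\|_2\le Cr_j$. Since $v$ vanishes on $D_j$,
\[
\|v\|_{L^2(U_j)}\le C\rho\sqrt{\log(\rho/r_j)}\,\|\nabla v\|_{L^2(U_j)} .
\]
Also $r_j\sqrt{\log(\rho/r_j)}\le Cr_*\sqrt\ell$. By the Cauchy-Schwarz inequality and \eqref{apriori}, the remaining term is at most $C\rho\,r_*\sqrt{\ell b}\,\|\nabla v\|_2=o(1/b)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
For $j\in J$ put $x_j=8\pi s_j/q^2$. Then
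\[
2s_j=\frac{q^2}{4\pi}x_j,\qquad\log\frac{R_j^2}{r_j^2}=\log\frac{8\pi^2\eta^2}q-\log x_j,\qquad x_j\le C\ell^{10}.
\]
By \eqref{J0}, $\sum_{J\setminus J_0}\theta_j^2\log x_j\le o(b)$. Let $\Psi(x)=x-1-\log x\ge0$. For $j\in J_0$,
\[
x_j-\theta_j^2\log x_j=\theta_j^2\big(1-\log\theta_j^2\big)+\theta_j^2\,\Psi(x_j/\theta_j^2)
\ge1-C(\theta_j-1)^2+\tfrac14\Psi(x_j/\theta_j^2).
\]
Together with \eqref{squares} and \eqref{boot}, this yields
\[
\sum_{j\in J}\theta_j^2\log\frac{R_j^2}{r_j^2}+\sum_{j\in J_0}x_j
\ge b\Big(\log\frac{8\pi^2\eta^2}q+1\Big)+\frac14\sum_{j\in J_0}\Psi(x_j/\theta_j^2)-o(b).
\]
Now combine Lemmas~\ref{dipole}, \ref{onsager} and \ref{local}. The terms containing $\log\eta$ cancel, and by \eqref{cstar} we get
\begin{equation}\label{final}
\Lambda-L\ge\frac{\Lambda^2}{4\pi b}\Big(\log\frac b\Lambda+c_*-4\pi\eta^2\Big)+\frac{q^2}{16\pi}\sum_{j\in J_0}\Psi(x_j/\theta_j^2)-o\Big(\frac1b\Big).
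\end{equation}
Since $\eta$ is arbitrary, the proposition follows. This completes the proof of Theorem A.
\end{proof}

\section{Almost maximizers and mixed problems}\label{sec:app}

\begin{proof}[Proof of Theorem B]
We keep the notation of Section~\ref{sec:upper}, and let $L_j=\mu(\pa D_j)$.

\smallskip
\noindent\underline{Lengths.}
Let $J_1$ be the set of $j\in J_0$ for which $U_j$ meets no boundary component other than $\pa D_j$. Suppose that $\pa D_i$ meets some $U_j$ with $j\ne i$. Then $i\notin J_0$, and $D_i$ is either large or has radius at most $r_*$. It meets at most $C(1+r_i^2/\rho^2)$ of the disks $U_j$. By Lemma~\ref{small} and \eqref{J0}, we conclude that $|J_1|=b-o(b)$.

Let $Q(\psi)=\int_\Om|\nabla\psi|^2-\int|\psi|^2d\mu$, and let $\psi_0=\zeta u$. By \eqref{pde}, \eqref{almost} and \eqref{boot},
\[
Q(\psi_0)=\int\tilde V-L\le\Lambda-L-\int|\nabla v|^2\le\frac{C\log\ell}b .
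\]
For Lipschitz $\chi$, the equation $\Delta\zeta=V\zeta$ gives
\[
Q(\psi_0,\chi\psi_0)=\int\chi\,d(\nu-\mu),\qquad
\int_\Om|\nabla(\chi\psi_0)|^2=\int_\Om\zeta^2|\nabla\chi|^2+\int\chi^2d\nu .
\]
The form $Q$ is nonnegative on maps of $\mu$-mean zero, and $\psi_0$ is such a map. Apply the Cauchy-Schwarz inequality to $\psi_0$ and to $\chi\psi_0$ minus its mean. This gives
\[
\Big(\int\chi\,d(\nu-\mu)\Big)^2\le\frac{C\log\ell}b\Big(\int|\nabla\chi|^2+\int\chi^2d\nu\Big).
\]
Let $\chi_j$ be a logarithmic cutoff that equals $1$ on $D_j$, is supported in $U_j$, and has energy $O(1/\ell)$. Taking $\chi=\sum_{j\in J_1}(\theta_jq-L_j)\chi_j$, we obtain
\[
\sum_{j\in J_1}(\theta_jq-L_j)^2\le\frac{C\log\ell}{b\,\ell}=o(bq^2).
\]
Since $S=o(b)$, this proves (i). The retained components have total length $\Lambda-o(1)$, so equidistribution follows from the weak convergence of $\mu_b$.

\smallskip
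\noindent\underline{Radii.}
The set $J_0$ and the numbers $x_j$ and $\theta_j$ do not depend on $\eta$. Hence \eqref{final} and Theorem A give $\sum_{J_0}\Psi(x_j/\theta_j^2)=o(b)$. After discarding $o(b)$ more indices, we have $x_j\to1$ uniformly, that is,
\[
r_j\sqrt{V(p_j)/2}=(1+o(1))\frac q{4\pi}.
\]
By equidistribution we may also discard $o(b)$ centers near the zeros of $V_0$, so that $V/V_0\to1$ uniformly on the remaining disks. Since $g_0=\frac12V_0h_0$, this is (ii).
\end{proof}

\begin{proof}[Proof of Theorem C]
The upper bound follows from \eqref{ad} and Theorem A.

For the lower bound, carry out the construction of Section~\ref{sec:lower} on the round sphere, with $2(b-1)$ in place of $b$. Choose the blocks and the auxiliary holes in the open upper hemisphere, and reflect them in the equator. By uniqueness, $v_0$, $\varphi_0$, $v$ and $\mu$ are invariant under the reflection.

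Add symmetric pairs of very small holes until each hemisphere contains exactly $b-1$ holes. Then add $m$ very small holes centered on the equator. We can do this while changing $\sigma_1L$ by $o(1/b)$.

The upper half of the resulting surface has a boundary decomposition of type $(b;b-1;m)$, with $\pa_*\Om$ contained in the equator. Its Steklov-Neumann and Steklov-Dirichlet eigenfunctions extend by even and odd reflection to Steklov eigenfunctions of the whole surface. So $\sigma_1^N$ and $\sigma_0^D$ are both at least $\sigma_1$, while $\pa_S\Om$ carries half of the boundary length. Lemmas~\ref{length} and \ref{index} give the result after letting $\delta\to0$.
\end{proof}

\begin{remark}
Joining $k$ surfaces by thin strips, as in \cite{FS20}, shows that $\Sigma_k(S^2,b)\ge k\,\Sigma_1(S^2,\lfloor b/k\rfloor)$. Theorem A therefore gives, for every fixed $k$,
\begin{equation}\label{higher}
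\Sigma_k(S^2,b)\ge8\pi k-\frac{16\pi k^2}b\Big(\log\frac b{4k}+1+2C_{\log}\Big)-o\Big(\frac1b\Big).
\end{equation}
We have not proved the reverse inequality for $k\ge2$. Maximizing sequences for $\lambda_k$ on the sphere then degenerate, and Lemma~\ref{test} does not apply to them.
\end{remark}

\noindent\textbf{Conjecture.} Equality holds in \eqref{higher} for every $k$.

\begin{thebibliography}{99}

\bibitem{AD} T. Arias-Marco, E. B. Dryden, C. S. Gordon, A. Hassannezhad, A. Ray and E. Stanhope, \emph{Applications of possibly hidden symmetry to Steklov and mixed Steklov problems on surfaces}, arXiv:2301.09010.

\bibitem{BS} L. B\'etermin and E. Sandier, \emph{Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere}, Constr. Approx. 47 (2018).

\bibitem{CS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, preprint, 2025.

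\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995).

\bibitem{FS16} A. Fraser and R. Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. 203 (2016), 823--890.

\bibitem{FS20} A. Fraser and R. Schoen, \emph{Some results on higher eigenvalue optimization}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{GKL} A. Girouard, M. Karpukhin and J. Lagac\'e, \emph{Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems}, Geom. Funct. Anal. 31 (2021).

\bibitem{GL} A. Girouard and J. Lagac\'e, \emph{Large Steklov eigenvalues via homogenisation on manifolds}, Invent. Math. 226 (2021).

\bibitem{Ha} A. Haas, \emph{Linearization and mappings onto pseudocircle domains}, Trans. Amer. Math. Soc. 282 (1984).

\bibitem{He} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.

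\bibitem{KOO} C.-Y. Kao, B. Osting and \'E. Oudet, \emph{Computation of free boundary minimal surfaces via extremal Steklov eigenvalue problems}, ESAIM Control Optim. Calc. Var. 27 (2021).

\bibitem{KL} M. Karpukhin and J. Lagac\'e, \emph{Flexibility of Steklov eigenvalues via boundary homogenisation}, Ann. Math. Qu\'e. 48 (2024).

\bibitem{KNPS} M. Karpukhin, M. Nahon, I. Polterovich and D. Stern, \emph{Stability of isoperimetric inequalities for Laplace eigenvalues on surfaces}, J. Differential Geom. 129 (2025).

\bibitem{KPS} M. Karpukhin, R. Petrides and D. Stern, \emph{Existence of metrics maximizing the first Laplace eigenvalue on closed surfaces}, preprint, 2025.

\bibitem{KS1} M. Karpukhin and D. Stern, \emph{From Steklov to Laplace: free boundary minimal surfaces with many boundary components}, Duke Math. J. 173 (2024).

\bibitem{KS2} M. Karpukhin and D. Stern, \emph{Min-max harmonic maps and a new characterization of conformal eigenvalues}, J. Eur. Math. Soc. 26 (2024).

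\bibitem{Kok} G. Kokarev, \emph{Variational aspects of Laplace eigenvalues on Riemannian surfaces}, Adv. Math. 258 (2014).

\bibitem{La} A. B. Lauritsen, \emph{Floating Wigner crystal and periodic jellium configurations}, J. Math. Phys. 62 (2021).

\bibitem{Ma} B. Maskit, \emph{Canonical domains on Riemann surfaces}, Proc. Amer. Math. Soc. 106 (1989).

\bibitem{MS} H. Matthiesen and A. Siffert, \emph{Existence of metrics maximizing the first eigenvalue on non-orientable surfaces}, J. Spectr. Theory 11 (2021).

\bibitem{P14} R. Petrides, \emph{Existence and regularity of maximal metrics for the first Laplace eigenvalue on surfaces}, Geom. Funct. Anal. 24 (2014).

\bibitem{P24} R. Petrides, \emph{Geometric spectral optimization on surfaces}, preprint, 2024.

\bibitem{RS} N. Rougerie and S. Serfaty, \emph{Higher-dimensional Coulomb gases and renormalized energy functionals}, Comm. Pure Appl. Math. 69 (2016).

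\bibitem{SS} E. Sandier and S. Serfaty, \emph{From the Ginzburg-Landau model to vortex lattice problems}, Comm. Math. Phys. 313 (2012).

\bibitem{Sm} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer 20 (1998).

\bibitem{W} R. Weinstock, \emph{Inequalities for a classical eigenvalue problem}, J. Rational Mech. Anal. 3 (1954).

\end{thebibliography}

\end{document}
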